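\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\rhob}{\bar\rho}
\newcommand{\ub}{\bar u}
\newcommand{\Hida}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\vep}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
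\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\title{Vanishing of $\mu$-invariants in twisted Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $\rhob:G_\Q\to\GL_2(k)$ be a modular
representation over a finite field of characteristic $p$. Suppose that $\rhob$
is absolutely irreducible, $p$-ordinary and $p$-distinguished, and fix a
$p$-stabilization. Write $\Hida(\rhob)$ for its Hida family. Each
$f\in\Hida(\rhob)$ has Iwasawa invariants $\mu^*(f,\omega^i)$ and
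$\lambda^*(f,\omega^i)$, where $*\in\{\alg,\an\}$ and $\omega$ is the
Teichm\"uller character.

Emerton, Pollack and Weston \cite{EPW} proved that $\mu^*(f,\omega^i)$ vanishes
either for every $f\in\Hida(\rhob)$ or for none. The first case is denoted
$\mu^*(\rhob,\omega^i)=0$. In that case they proved that
\begin{equation}\label{eq:epw}
\lambda^*(f_1,\omega^i)-\lambda^*(f_2,\omega^i)
=\sum_{\ell\mid N_1N_2}\bigl(e_\ell(\mathfrak a_2,\omega^i)-e_\ell(\mathfrak a_1,\omega^i)\bigr),
\end{equation}
where $f_j$ has tame level $N_j$ and lies on the branch $\mathfrak a_j$, and
$e_\ell$ is the $\lambda$-invariant of the Euler factor at $\ell$. Greenberg's
conjecture predicts that the first case always occurs. In this paper we prove
that, for every $p$, $\rhob$ and $i$, it occurs on the analytic side for a
positive proportion of the Hida families in a natural set of twists of $\rhob$.

Let $N$ be the tame level of some member of $\Hida(\rhob)$. Let $\cX$ be the set
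of primitive Dirichlet characters whose conductor $n$ is prime to $Np$ and
satisfies $p\nmid\varphi(n)$, ordered by conductor. For $\psi\in\cX$ the
representation $\rhob\otimes\psi$ satisfies the same hypotheses as $\rhob$, and
distinct $\psi$ give distinct Hida families.

\begin{mthm}\label{mthm:1}
Fix $i$. The characters $\psi\in\cX$ with
$\mu^{\an}(\rhob\otimes\psi,\omega^i)=0$ have positive lower density in $\cX$.
The number of them with conductor at most $X$ is
$$\gg X^2(\log X)^{-1/(p-1)}.$$
Both statements remain true if the parity of $\psi$ is prescribed.
\end{mthm}

No averaging over the conductor is needed. Theorem~\ref{mthm:1} comes from a
bound for each modulus, which for prime moduli reads as follows.

\begin{mthm}\label{mthm:2}
There are constants $c,C>0$ depending only on $p$, and a finite set of primes
$\cQ$ depending only on $p$ and $N$, with the following property. For every $i$
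and every prime $m\not\equiv1\pmod p$ with $m\nmid Np$ and $m\notin\cQ$, there
is a $q\in\cQ$ such that
$$\mu^{\an}(\rhob\otimes\psi,\omega^i)=0$$
for at least $cm-C$ of the characters $\psi$ modulo $mq$.
\end{mthm}

Both theorems are deduced from Theorem~\ref{thm:count}. Combined with
\cite{EPW}, the first gives an unconditional form of \eqref{eq:epw}.

\begin{mcor}\label{mcor:1}
Fix $i$. For $\psi$ in a subset of $\cX$ of positive lower density, every form
in $\Hida(\rhob\otimes\psi)$ has $\mu^{\an}(\cdot,\omega^i)=0$, and
\eqref{eq:epw} holds throughout this family with $*=\an$.
\end{mcor}

Kato's divisibility carries the result over to Selmer groups under his usual
hypothesis on the image of Galois:
\begin{itemize}
\item[(Im)] $\Hida(\rhob)$ contains the $p$-stabilization of a newform $g$ of
level prime to $p$ such that, in a suitable basis of a stable lattice,
$\rho_g(G_{\Q(\mu_{p^\infty})})$ contains $\SL_2(\Zp)$.
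\end{itemize}

\begin{mcor}\label{mcor:2}
Assume {\rm(Im)} and fix $i$. For $\psi$ in a subset of $\cX$ of positive lower
density,
$$\mu^{\alg}(\rhob\otimes\psi,\omega^i)=\mu^{\an}(\rhob\otimes\psi,\omega^i)=0.$$
For these $\psi$, both versions of \eqref{eq:epw} hold on
$\Hida(\rhob\otimes\psi)$, and the $\omega^i$-part of the main conjecture for
one member of this family implies it for all members.
\end{mcor}

We do not prove Greenberg's conjecture itself, which asserts the vanishing for
every $\psi$. Nor do we obtain density one. Remark~\ref{rem:limits} explains
where the method stops.

\subsection{Greenberg's conjecture}

The conjecture was formulated for elliptic curves in \cite[Conj.~1.11]{Gr}. It
is the analogue for modular forms of the theorem of Ferrero and Washington
\cite{FW}. The $p$-adic $L$-function of $f$ is a measure on $\Zp^\times$, and
there are two things to show. The first is that this measure is non-zero modulo
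$p$. The second is that each of its $p-1$ components under the roots of unity of
$\Zp$ is non-zero modulo $p$.

The first problem concerns the generation of homology by modular symbols of
$p$-power denominator, a question studied by Sun and by Kim and Sun (see
\cite[\S1.4]{HY}). He and Yan \cite{HY} prove the generation statement using the
congruence subgroup property. They deduce the analytic conjecture at $p=2$ and
$p=3$ for weight two forms of trivial character. For $p\ge5$ they reduce the
second problem to a conjecture on the joint distribution of cusps.

When the form is fixed and $p$ is large, archimedean estimates become available.
Geng and Zhai \cite{GZ} prove Greenberg's conjecture for a given elliptic curve
at all but finitely many primes. Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} bound
the mean of the $\mu$-invariants over the Galois orbit of a given weight two
newform by a constant less than one, again for large $p$.

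When $p$ is fixed and the twist varies, one can instead look for twisted
$L$-values that are units, a question going back to Ash and Stevens \cite{AS}.
For elliptic curves, Lee and Sun \cite[Thm.~D]{LS} obtain a residual
non-vanishing statement for $\gg X$ of the roughly $X^2$ characters of modulus
at most $X$. Our argument uses the whole $p$-adic $L$-function and does not
produce unit $L$-values.

\subsection{Rigid configurations of cusps}

A measure-valued modular symbol attaches a measure $P_r$ on $\Zp$ to each cusp
$r$, up to a common translation. The difference $P_s-P_r$, read in the
coordinate in which $r=\infty$ and $s=0$, is a linear combination of $p$-adic
$L$-functions of twists. If these have positive $\mu$-invariant at $\omega^i$,
then one of the $p-1$ components of $P_s-P_r$ vanishes modulo $p$.

For a single pair $(r,s)$ this says nothing about the other components. However,
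the decomposition into components changes with the pair. Our main technical
result, Theorem~\ref{thm:rigid}, provides finitely many pairs for which these
conditions together confine all the differences $P_s-P_r$ to a
finite-dimensional space. This is a statement about the mod $p$ Iwasawa algebra
of a congruence subgroup of $\SL_2(\Zp)$. Its proof uses the theorem of Ardakov,
Wei and Zhang \cite{AWZ} on the two-sided ideals of that algebra.

We apply it to a space of about $m$ linearly independent translates of the
modular symbol of $\rhob$. Each pair of cusps imposes on this space at most one
linear condition for every twist with $\mu=0$, and one further condition.
Together the conditions leave a subspace of bounded dimension. There must
therefore be $\gg m$ such twists.

\subsection{Overview of the paper}

Section~\ref{sec:rigid} proves the rigidity theorem and involves no modular
forms. In Section~\ref{sec:symbols} we relate measure-valued modular symbols to
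twisted $p$-adic $L$-functions and establish the linear independence that we
need. In Section~\ref{sec:analytic} we realize a rigid configuration by rational
cusps and prove Theorems~\ref{mthm:1} and~\ref{mthm:2}. The last section treats
Selmer groups and gives examples.

\subsection*{Notation}

We put $w=p-1$ and write $\Delta\subset\Zp^\times$ for the group of $w$th roots
of unity. We set
$$u(x)=\mat1x01,\qquad \ub(x)=\mat10x1,\qquad t(a)=\mat a001.$$
Let $I\subset\GL_2(\Zp)$ be the group of matrices that are upper triangular
modulo $p$. It acts on $\Zp$ by fractional linear transformations. It therefore
acts by push-forward on the space $V$ of $\Fp$-valued measures on $\Zp$, and on
$V_k=V\otimes_{\Fp}k$. We write $V^{(j)}$ for the subspace of $V$ on which
$t(\zeta)$ acts by $\zeta^j$ for all $\zeta\in\Delta$, and $\pr_j$ for the
projection onto it. The Dirac measure at $0$ is $\delta_0$.

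The finite field $k$ is enlarged whenever necessary. Characters of order prime
to $p$ are identified with their reductions. When $\psi$ is imprimitive,
$\rhob\otimes\psi$ denotes the twist by the associated Galois character.

\section{Rigidity}\label{sec:rigid}

\subsection{The Iwasawa algebra}

Let $H$ be the kernel of $\SL_2(\Zp)\to\SL_2(\Fp)$, a uniform pro-$p$ group of
dimension three. Let $H^+$, $H^-$ and $H^0$ be its subgroups of upper
triangular, lower triangular and diagonal matrices. Put $\Omega=\Fp[[H]]$, with
maximal ideal $\m$. For the $\m$-adic filtration we have
$$\gr\Omega=\Fp[X,Y,Z],$$
where $X,Y,Z$ are the symbols of $u(p)-1$, $\ub(p)-1$ and $\tau-1$, and
$\tau=\diag(1+p,(1+p)^{-1})$; see \cite[Ch.~7]{DDMS}. In particular $\Omega$ is
a Noetherian domain.

By \cite[Thm.~C]{AWZ}, the only prime ideals of $\Omega$ are $0$ and $\m$. A
proper ideal of a Noetherian ring contains a product of primes that contain it,
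so this can be restated as follows.

\begin{thm}[Ardakov--Wei--Zhang]\label{thm:awz}
Every non-zero two-sided ideal of $\Omega$ contains a power of $\m$.
\end{thm}

Conjugation by the $t(\zeta)$ gives a grading
$\Omega=\bigoplus_{j\in\Z/w}\Omega_j$, where $\zeta\in\Delta$ acts on $\Omega_j$
by $\zeta^j$. Let $E$ be the component of $u(p)-1$ in $\Omega_1$, and let $F$ be
the component of $\ub(p)-1$ in $\Omega_{-1}$. Their symbols are $X$ and $Y$, and
$$\Fp[[u(p\Zp)]]=\Fp[[E]],\qquad \Fp[[\ub(p\Zp)]]=\Fp[[F]].$$
Put $\cA^\pm=\Fp[[H^\pm]]\cap\Omega_0$. Each element of $\Fp[[H^+]]$ is uniquely
a series $\sum_jc_jE^j$ with $c_j\in\Fp[[H^0]]$. Thus $\Fp[[H^+]]$ is a free left
$\cA^+$-module on $1,E,\dots,E^{w-1}$. The same holds for $H^-$, $\cA^-$ and $F$.

Let $\cA\subset\Omega_0$ be the closed subalgebra generated by $\cA^+$ and
$\cA^-$. With the filtrations induced from $\Omega$,
$$\Fp[X^w,Y^w,Z]\subset\gr\cA\subset\gr\Omega_0=\Fp[X^w,Y^w,XY,Z].$$
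The ring $\gr\Omega$ is finite over the first of these. It follows that $\cA$ and
$\Omega_0$ are complete local Noetherian domains, and that $\Omega$ is finitely
generated over each of them on either side.

We will use the following observation. Let $R$ be a Noetherian domain and $M$ an
$(R,R')$-bimodule that is finitely generated over $R'$ and torsion over $R$.
Then $M$ has non-zero annihilator in $R$. Indeed, this annihilator is the
intersection of the annihilators of finitely many $R'$-generators, and finitely
many non-zero left ideals of an Ore domain have non-zero intersection.

\begin{lemma}\label{lem:ideals}
Every non-zero two-sided ideal $\mathfrak c$ of $\Omega_0$ contains a power of
$E^w$.
\end{lemma}

\begin{proof}
The $(\Omega,\Omega_0)$-bimodule $\Omega/\Omega\mathfrak c$ is finitely
generated on the right. By the Ore condition it is torsion on the left. Its left
annihilator is therefore a non-zero two-sided ideal of $\Omega$, and so contains
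some $\m^e$. Hence $E^{we}\in\Omega\mathfrak c\cap\Omega_0=\mathfrak c$.
\end{proof}

\begin{prop}\label{prop:conductor}
There is an $e\ge1$ such that $E^{we}\Omega_0\subset\cA$.
\end{prop}

\begin{proof}
An element of $H$ congruent to $1$ modulo $p^{j+1}$ is a $p^j$th power in $H$,
and so lies in $1+\m^{p^j}$. Commutators in $H$ are congruent to $1$ modulo
$p^2$. Hence $[\m,\m]\subset\m^p$, and then $[\m^2,\m]\subset\m^{p+1}$. Moreover
$$u(p)\ub(p)u(-p)\ub(-p)\equiv\diag(1+p^2,1-p^2)\equiv\tau^p\pmod{p^3}.$$
It follows that $[E,F]=EF-FE$ has symbol $Z^p$. The element
$$[E^w,F^w]=\sum_{0\le a,b<w}E^aF^b[E,F]F^{w-1-b}E^{w-1-a}$$
of $\cA$ therefore has symbol $w^2X^{w-1}Y^{w-1}Z^p\ne0$. Consequently $XY$ lies
in the fraction field of $\gr\cA$. So $\gr\Omega_0/\gr\cA$ is a finitely
generated torsion $\gr\cA$-module, and its Krull dimension is at most two.

Define the dimension of a finitely generated $\cA$-module as the Krull dimension
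of its graded module for a good filtration. Since $\cA$ is complete and $\gr\cA$
is commutative and Noetherian, this is independent of the filtration and does
not increase on passing to submodules \cite{LvO}. Now $\Omega_0/\cA$ has
dimension at most two on either side, while $\cA$ has dimension three. Thus
$\Omega_0/\cA$ contains no copy of $\cA$, and so is torsion on either side.

By the observation above there are non-zero $a,b\in\cA$ with
$a\Omega_0\subset\cA$ and $\Omega_0b\subset\cA$. Then $\Omega_0ba\Omega_0$ is a
non-zero two-sided ideal of $\Omega_0$ contained in $\cA$, and we apply
Lemma~\ref{lem:ideals} to it.
\end{proof}

\subsection{Configurations}

For $x,y\in p\Zp$ define $h(x,y)\in H$ by
$$h(x,y)^{-1}=(1-xy)^{-1/2}\mat1yx1.$$
This element sends $1/x$ to $\infty$ and $y$ to $0$. The map
$(d,x,y)\mapsto d\,h(x,y)$ is a homeomorphism from $H^0\times(p\Zp)^2$ onto $H$.
A matrix computation gives
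\begin{equation}\label{eq:cosets}
h(x,y)\in H^0\,u\bigl(\tfrac{-y}{1-xy}\bigr)\,\ub(-x),\qquad
h(x,y)\in H^0\,\ub\bigl(\tfrac{-x}{1-xy}\bigr)\,u(-y).
\end{equation}

\begin{definition}
A \emph{configuration} of size $S\ge w$ is a point
$$z=(x_1,\dots,x_S;y_1,\dots,y_S)\in(p\Zp)^{2S}$$
such that $x_a\equiv y_a\equiv pa\pmod{p^2}$ for $1\le a\le w$.
\end{definition}

Fix a configuration. Modulo the maximal ideal of $\cA^+$, the left
$\cA^+$-module $\Fp[[H^+]]$ becomes $\Fp[E]/E^w$. By \eqref{eq:cosets}, for
$b\le w$ the image of $h(x,y_b)\ub(x)$ in this quotient is $u(p)^{-b}$. These $w$
images form a basis. Hence, for every $x$,
\begin{equation}\label{eq:basis}
h(x,y_1),\dots,h(x,y_w)\ \text{ is an $\cA^+$-basis of }\ \Fp[[H^+]]\,\ub(-x).
\end{equation}
In the same way $h(x_1,y),\dots,h(x_w,y)$ is an $\cA^-$-basis of
$\Fp[[H^-]]\,u(-y)$. So there are unique $\alpha_b(x,y)\in\cA^+$ and
$\beta_a(x,y)\in\cA^-$ with
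\begin{equation}\label{eq:alphabeta}
h(x,y)=\sum_{b\le w}\alpha_b(x,y)\,h(x,y_b)=\sum_{a\le w}\beta_a(x,y)\,h(x_a,y).
\end{equation}
They are continuous functions of $x$, $y$ and $z$, and they involve only the
coordinates of $z$ of index at most $w$.

Let $M(z)$ be the left $\cA$-module with generators $[a,b]$, for
$1\le a,b\le S$, and relations
\begin{equation}\label{eq:relations}
[a,b]=\sum_{b'\le w}\alpha_{b'}(x_a,y_b)\,[a,b'],\qquad
[a,b]=\sum_{a'\le w}\beta_{a'}(x_a,y_b)\,[a',b].
\end{equation}

\begin{definition}
The configuration $z$ is \emph{rigid} if the $\cA$-linear map $M(z)\to\Omega$
sending $[a,b]$ to $h(x_a,y_b)$ is an isomorphism.
\end{definition}

\begin{prop}\label{prop:exist}
For some $S$ there is a non-empty open set of rigid configurations of size $S$.
\end{prop}

\begin{proof}
Let $L$ be the free left $\cA$-module on the $[a,b]$ with $a,b\le w$. Define
$\varpi_z:L\to\Omega$ by $[a,b]\mapsto h(x_a,y_b)$, and put
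\begin{align*}
\sigma_z(x,y)&=\sum_{a,b\le w}\alpha_b(x,y)\,\beta_a(x,y_b)\,[a,b],\\
\sigma'_z(x,y)&=\sum_{a,b\le w}\beta_a(x,y)\,\alpha_b(x_a,y)\,[a,b].
\end{align*}
Both elements map to $h(x,y)$, so $r_z=\sigma_z-\sigma'_z$ takes values in
$\ker\varpi_z$. Using \eqref{eq:relations} to eliminate the generators with
$a>w$ or $b>w$, we find that $M(z)$ is the quotient of $L$ by the submodule
generated by the $r_z(x_a,y_b)$, $1\le a,b\le S$. The image of $\varpi_z$ is
compact and contains $H$, so $\varpi_z$ is surjective. Thus $z$ is rigid if and
only if the $r_z(x_a,y_b)$ generate $\ker\varpi_z$.

Start with any configuration $z$ of size $w$. Let $R\subset L$ be generated by
the $r_z(x,y)$ for \emph{all} $x,y\in p\Zp$. It is finitely generated, hence
closed. We claim that $R=\ker\varpi_z$. The continuous map
$$s:H\to L/R,\qquad d\,h(x,y)\mapsto d\,\sigma_z(x,y)\quad(d\in H^0),$$
extends to a continuous $\Fp$-linear map on $\Omega$. Fix $x$. We have
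$\sigma_z(x,y)=\sum_b\alpha_b(x,y)\sigma_z(x,y_b)$. So on the coset
$H^+\ub(-x)$, the map $s$ agrees with the $\cA^+$-linear map that sends the basis
\eqref{eq:basis} to the $\sigma_z(x,y_b)$. By continuity the two maps agree on
$\Fp[[H^+]]\ub(-x)$. These cosets cover $H$, so $s$ is $\cA^+$-linear. Since
$\sigma_z\equiv\sigma'_z$ modulo $R$, the symmetric argument shows that $s$ is
$\cA^-$-linear. It is therefore $\cA$-linear. Finally $s(h(x_a,y_b))=[a,b]$ for
$a,b\le w$, so $s\circ\varpi_z$ is the projection $L\to L/R$. This proves the
claim.

Finitely many of the $r_z(x,y)$ generate $R$. Appending the corresponding $x$
and $y$ to $z$ gives a rigid configuration, which we again call $z$.

It remains to show that every $z'=(x'_a;y'_b)$ close to $z$ is rigid. Define an
endomorphism $\Theta$ of $L$ by $[a,b]\mapsto\sigma_z(x'_a,y'_b)$. Then
$\varpi_{z'}=\varpi_z\circ\Theta$. As $z'\to z$ the map $\Theta$ tends to the
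identity, so it is invertible for $z'$ close to $z$, and then it carries
$\ker\varpi_{z'}$ onto $R$. The elements $\Theta(r_{z'}(x'_a,y'_b))$ lie in $R$
and tend to the generators $r_z(x_a,y_b)$. If $\m_\cA$ is the maximal ideal of
$\cA$, then $\m_\cA R$ is closed and of finite index in $R$, hence open. By
Nakayama's lemma these elements generate $R$ once $z'$ is close enough to $z$.
\end{proof}

We fix such an $S$ for the rest of the paper. It depends only on $p$.

\subsection{Measures}

The space $V$ is a compact $\Omega$-module, and
$\Omega_jV^{(l)}\subset V^{(j+l)}$. In particular $\pr_i$ commutes with
$\Omega_0$. We need two properties of $V$.

First, $u(x)$ acts by translation on $V=\Fp[[\Zp]]$. Thus $V$ is free of rank $p$
over $\Fp[[E]]$. So $V$ is finitely generated over $\Omega$, and $E$ is injective
on it.

Second, the kernel of $F$ on $V$ is $\Fp\delta_0$. Indeed, this kernel consists
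of the measures invariant under $\ub(p\Zp)$. On $\Zp\setminus\{0\}$ that group
acts by translation by $p\Zp$ in the coordinate $1/x$. Since $p\Zp$ carries no
non-zero translation-invariant $\Fp$-valued measure, an invariant measure is
supported at $0$.

\begin{thm}\label{thm:rigid}
There is a constant $C_0$, depending only on $p$, with the following property.
Let $z$ be a rigid configuration of size $S$, let $i\in\Z/w$, and let $k$ be a
finite field of characteristic $p$. Then the solutions
$(P_1,\dots,P_S,Q_1,\dots,Q_S)\in V_k^{2S}$ of
\begin{equation}\label{eq:system}
P_1=0,\qquad \pr_i\bigl(h(x_a,y_b)(Q_b-P_a)\bigr)=0\quad(1\le a,b\le S)
\end{equation}
form a $k$-vector space of dimension at most $C_0$.
\end{thm}

\begin{proof}
The equations are defined over $\Fp$, so we may take $k=\Fp$. Put
$$\widetilde V=\Hom_{\Omega_0}(\Omega,V^{(i)}),$$
the homomorphisms being those of left modules. This is a left $\Omega$-module
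under $(\eta'\theta)(\eta)=\theta(\eta\eta')$. Define an $\Omega$-linear map
$\iota:V\to\widetilde V$ by $\iota(v)(\eta)=\pr_i(\eta v)$. It is injective,
because $\iota(v)(E^j)=E^j\pr_{i-j}(v)$. For $\theta\in\widetilde V$ we have
\begin{equation}\label{eq:key}
E^w\theta=\iota\Bigl(\sum_{j=0}^{w-1}E^{w-j}\theta(E^j)\Bigr),\qquad
F^w\theta=\iota\Bigl(\sum_{j=0}^{w-1}F^{w-j}\theta(F^j)\Bigr).
\end{equation}
To check the first identity, evaluate at $\eta\in\Omega_j$ with $0\le j<w$. Since
$\eta E^{w-j}\in\Omega_0$, both sides give $\eta E^{w-j}\theta(E^j)$. The second
is checked in the same way.

We next show that $\iota$ has finite cokernel. By \eqref{eq:key} the annihilator
of the cokernel contains $E^w$. By Theorem~\ref{thm:awz} it contains some $\m^e$.
Each $\theta$ thus defines an element $\eta\mapsto\iota^{-1}(\eta\theta)$ of
$\Hom_\Omega(\m^e,V)$. If this element is zero, then $\theta$ vanishes on $\m^e$.
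In that case $E^{we}\theta(\eta)=\theta(E^{we}\eta)=0$ for all $\eta$, so
$\theta=0$. We obtain an injection
$$\widetilde V/\iota(V)\hookrightarrow\Hom_\Omega(\m^e,V)/V=\Ext^1_\Omega(\Omega/\m^e,V).$$
The group $H$ satisfies Poincar\'e duality in dimension three \cite{Laz}, so
$\Ext^1_\Omega(\Fp,V)\cong\Tor_2^\Omega(\Fp,V)$. This is finite, because $V$ is
finitely generated over the Noetherian ring $\Omega$. As $\Omega/\m^e$ has finite
length, the cokernel of $\iota$ is finite.

The kernels of $E^w$ and $F^w$ on $V$ are finite. Hence so are their kernels
$K^+$ and $K^-$ on $\widetilde V$. These spaces depend only on $p$ and $i$.

Now take a solution of \eqref{eq:system}, and consider the elements
$$v_{ab}=\pr_i(h(x_a,y_b)P_a)=\pr_i(h(x_a,y_b)Q_b)\in V^{(i)}.$$
By \eqref{eq:alphabeta}, the first expression shows that they satisfy the first
family of relations in \eqref{eq:relations}. The second expression shows that
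they satisfy the second family. Since $z$ is rigid, there is a unique
$\cA$-linear map $\theta:\Omega\to V^{(i)}$ with $\theta(h(x_a,y_b))=v_{ab}$.

This map is $\Omega_0$-linear. Indeed, take $e$ as in
Proposition~\ref{prop:conductor}. For $\eta_0\in\Omega_0$ and $\eta\in\Omega$,
both $E^{we}$ and $E^{we}\eta_0$ lie in $\cA$, so
$$E^{we}\theta(\eta_0\eta)=\theta(E^{we}\eta_0\eta)=E^{we}\eta_0\theta(\eta).$$
We may cancel $E^{we}$ in $V$. Thus $\theta\in\widetilde V$.

By \eqref{eq:basis}, the element $\theta-\iota(P_a)$ vanishes on
$\Fp[[H^+]]\ub(-x_a)$. Likewise $\theta-\iota(Q_b)$ vanishes on
$\Fp[[H^-]]u(-y_b)$. It then follows from \eqref{eq:key} that
$$\ub(-x_a)\bigl(\theta-\iota(P_a)\bigr)\in K^+,\qquad
u(-y_b)\bigl(\theta-\iota(Q_b)\bigr)\in K^-.$$
This defines a linear map from the space of solutions to
$(K^+)^S\times(K^-)^S$. A solution in its kernel has all $P_a$ and $Q_b$ equal,
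and so is zero because $P_1=0$. We may therefore take $C_0$ to be the maximum
over $i$ of $S(\dim K^++\dim K^-)$.
\end{proof}

\section{Modular symbols and $p$-adic $L$-functions}\label{sec:symbols}

\subsection{Modular symbols modulo $p$}

A \emph{symbol} is an additive map $\xi$ from the degree zero divisors on
$\PP^1(\Q)$ to $k$. We write $\{r,s\}=(s)-(r)$ and $(\xi|\gamma)(D)=\xi(\gamma D)$.
If $\vep$ is a Dirichlet character and $\gamma$ is a matrix, then $\vep(\gamma)$
denotes the value of $\vep$ on the lower right entry of $\gamma$.

A symbol has level $M$ and character $\vep$ if $\xi|\gamma=\vep(\gamma)\xi$ for
all $\gamma\in\Gamma_0(M)$. We always take $M$ divisible by $p$. For a prime
$\ell\nmid M$ we then have
$$T_\ell\xi=\sum_{b\bmod\ell}\xi|\mat1b0\ell+\vep(\ell)\,\xi|t(\ell).$$
We say that $\xi$ \emph{belongs to} a representation
$\varrho:G_\Q\to\GL_2(k)$, unramified outside $M$, if
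$T_\ell\xi=\tr\varrho(\Frob_\ell)\,\xi$ and $\det\varrho(\Frob_\ell)=\ell\vep(\ell)$
for all $\ell\nmid M$. We call a symbol $\xi$ \emph{degenerate} if there is an
$M'$ such that $\xi(\{r,\gamma r\})=0$ for all cusps $r$ and all
$\gamma\in\Gamma(M')$.

\begin{lemma}\label{lem:degenerate}
Suppose that $\xi_1,\dots,\xi_s$ belong to pairwise non-isomorphic absolutely
irreducible representations $\varrho_1,\dots,\varrho_s$. If $\sum_j\xi_j$ is
degenerate, then every $\xi_j$ is zero.
\end{lemma}

\begin{proof}
Take $M'$ as in the definition and divisible by all the levels. Let
$\ell\equiv1\pmod{M'}$ be prime. For any cusp $r$, the cusps $\ell r$ and
$(r+M'b)/\ell$ are $\Gamma(M')$-equivalent to $r$. So $T_\ell$ acts on
$\sum_j\xi_j$ by $\ell+1=2$. The non-zero $\xi_j$ have distinct systems of
eigenvalues and are therefore linearly independent, so $T_\ell$ acts on each of
them by $2$.

Suppose $\xi_j\ne0$. By the Chebotarev theorem, $\varrho_j$ is unipotent on the
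normal subgroup $G_{\Q(\mu_{M'})}$. Being irreducible, it is trivial on that
subgroup. Its image is then abelian, which contradicts absolute irreducibility.
\end{proof}

For a prime $\ell$ and an integer $M\ge1$, let $G(\ell,M)$ be the group generated
by $u(M\Z[1/\ell])$ and $\ub(M\Z[1/\ell])$. It has finite index in
$\SL_2(\Z[1/\ell])$ by \cite{Va,Li}. Every subgroup of finite index in
$\SL_2(\Z[1/\ell])$ is a congruence subgroup by \cite{Men,Se}. Hence
\begin{equation}\label{eq:csp}
G(\ell,M)\supset\Gamma(M')\quad\text{for some }M'.
\end{equation}

Let $\xi$ have level $M$ and character $\vep$, and suppose that it belongs to
$\varrho$. Let $n$ be squarefree and prime to $M$. For a character $\psi$ modulo
$n$, not necessarily primitive, put
$$\xi_\psi=\sum_{c\in(\Z/n)^\times}\psi^{-1}(c)\,\xi|u(c/n).$$
The usual computation for twists shows that $\xi_\psi$ has level $Mn^2$ and
character $\vep\psi^2$, and belongs to $\varrho\otimes\psi$. Up to a non-zero
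scalar, the twist can be formed one prime of $n$ at a time. If $\ell\nmid M$ and
$a_\ell$ is the eigenvalue of $T_\ell$ on $\xi$, then
\begin{equation}\label{eq:hecke}
\sum_{b\bmod\ell}\xi|u(b/\ell)=a_\ell\,\xi|t(\ell)-\vep(\ell)\,\xi|t(\ell^2).
\end{equation}
The next statement is a form of Ihara's lemma, with the classical proof.

\begin{lemma}\label{lem:ihara}
If $\varrho$ is absolutely irreducible and $\xi\ne0$, then $\xi_\psi\ne0$.
\end{lemma}

\begin{proof}
By induction we may assume that $n=\ell$ is prime. Let $\xi'$ denote either side
of \eqref{eq:hecke}. If $\psi$ is trivial, then $\xi_\psi=\xi'-\xi$. Otherwise
$$\sum_{c\in(\Z/\ell)^\times}\psi(c)\,\xi_\psi|u(c/\ell)=\psi(-1)(\ell\xi-\xi').$$
Suppose that $\xi_\psi=0$. In either case we get a linear relation among $\xi$,
$\xi|t(\ell)$ and $\xi|t(\ell^2)$ whose first and last coefficients are non-zero.
For every $j\in\Z$, the symbol $\xi$ then lies in the span of $\xi|t(\ell^j)$ and
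$\xi|t(\ell^{j+1})$.

Now $\xi|t(\ell^j)$ is invariant under $u(\ell^{-j}\Z)$ and $\ub(M\ell^j\Z)$.
Letting $j\to\pm\infty$, we see that $\xi$ is invariant under $G(\ell,M)$. On
this group, $\gamma\mapsto\xi(\{r,\gamma r\})$ is a homomorphism independent of
$r$. It vanishes on the generators, since each of them fixes a cusp. By
\eqref{eq:csp} the symbol $\xi$ is degenerate, which contradicts
Lemma~\ref{lem:degenerate}.
\end{proof}

\subsection{Twisted $p$-adic $L$-functions}

We now fix $i$ and a sign $\kappa\in\{\pm1\}$. Call a positive integer $n$
\emph{admissible} if it is squarefree, prime to $Np$, and $p\nmid\varphi(n)$.
Call a character $\psi$ modulo such an $n$ \emph{good} if
$$\psi(-1)=\kappa\qquad\text{and}\qquad\mu^{\an}(\rhob\otimes\psi,\omega^i)=0.$$
Let $\mathcal G(n)$ be the number of good characters modulo $n$.

Specializing a branch of tame level $N$, choose $f\in\Hida(\rhob)$ of weight two
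on $\Gamma_1(Np)$. Take the part of its modular symbol on which $t(-1)$ acts by
$(-1)^i\kappa$, and scale it to be $p$-integral with non-zero reduction. This is
the normalization by a canonical period. From now on $\xi$ denotes the reduction.
It has level $Np$ and some character $\vep$, and it belongs to $\rhob$. It also
satisfies $\sum_{b\bmod p}\xi|\mat1b0p=\alpha\xi$ for some $\alpha\in k^\times$.

As in \cite{GS}, we lift $\xi$ to a symbol $\Xi$ with values in $V_k$ by setting
$$\Xi(D)(a+p^j\Zp)=\alpha^{-j}\,\xi\bigl(\mat{p^j}a01^{-1}D\bigr)\qquad(a\in\Z,\ j\ge0).$$
It satisfies
\begin{equation}\label{eq:equiv}
\Xi(\gamma D)=\vep(\gamma)\,\gamma\,\Xi(D)\qquad(\gamma\in\Gamma_0(Np));
\end{equation}
this also follows from the construction in Section~\ref{subsec:indep}. For $n$
admissible, $c\in(\Z/n)^\times$ and $\psi$ a character modulo $n$, put
$$\nu_{c/n}=u(-c/n)\,\Xi(\{\infty,c/n\}),\qquad
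\nu_\psi=\sum_{c\in(\Z/n)^\times}\psi^{-1}(c)\,\nu_{c/n}.$$
By \eqref{eq:equiv}, $\nu_{c/n}$ depends only on $c$ modulo $n$. Choosing the
representatives $c$ divisible by $p^j$, we find that
\begin{equation}\label{eq:measure}
\nu_\psi(a+p^j\Zp)=(\alpha\psi(p))^{-j}\,\xi_\psi(\{\infty,-a/p^j\}).
\end{equation}

\begin{prop}\label{prop:rank}
For admissible $n$, the measures $\pr_i(\nu_{c/n})$, $c\in(\Z/n)^\times$, span a
space of dimension at most $\mathcal G(n)+1$.
\end{prop}

\begin{proof}
Since $p\nmid\varphi(n)$, this space is spanned by the $\pr_i(\nu_\psi)$. It
suffices to show that $\pr_i(\nu_\psi)\in k\delta_0$ when $\psi$ is not good. The
element $t(-1)$ acts on $\nu_\psi$ by $(-1)^i\kappa\psi(-1)$, so
$\pr_i(\nu_\psi)=0$ if $\psi(-1)\ne\kappa$. We may thus assume that
$\psi(-1)=\kappa$ and that the $\mu$-invariant is positive on
$\Hida(\rhob\otimes\psi)$.

Suppose first that $\psi$ is primitive. Then $\sum_c\psi^{-1}(c)f(z+c/n)$ is a
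multiple of the $p$-stabilized newform $f\otimes\psi$. So $\xi_\psi$ is the
reduction of a $p$-integral multiple of the canonically normalized symbol of
$f\otimes\psi$ of sign $(-1)^i$. Up to the reflection $a\mapsto-a$, formula
\eqref{eq:measure} on $\Zp^\times$ is the definition of the $p$-adic $L$-function
attached to this symbol \cite{MTT}. As $\mu^{\an}(f\otimes\psi,\omega^i)>0$, the
measure $\pr_i(\nu_\psi)$ vanishes on $\Zp^\times$. Formula \eqref{eq:measure}
also gives $\nu_\psi(pU)=(\alpha\psi(p))^{-1}\nu_\psi(U)$ for compact open
$U\subset\Zp$. Hence $\pr_i(\nu_\psi)$ vanishes on every $p^j\Zp^\times$, and is
a multiple of $\delta_0$.

In general let $\psi'$ be the primitive character underlying $\psi$. By
\eqref{eq:hecke}, $\xi_\psi$ is a linear combination of symbols
$\xi_{\psi'}|t(d)$ with $d\mid n^2$. So $\nu_\psi$ is a linear combination of the
$t(d)^{-1}\nu_{\psi'}$. The operators $t(d)$ commute with $\pr_i$ and fix
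$\delta_0$, and the result follows.
\end{proof}

\subsection{Linear independence}\label{subsec:indep}

Before projecting by $\pr_i$, there are no relations at all. The following
proposition is a variant of the generation theorem of He and Yan
\cite[Thm.~1.4]{HY}, and like theirs it rests on the congruence subgroup
property. We give a direct proof, passing from $\Zp$ to $\PP^1(\Qp)$ in the manner
of \cite{Dar}.

\begin{prop}\label{prop:indep}
For admissible $n$, the measures $\nu_{c/n}$, $c\in(\Z/n)^\times$, are linearly
independent over $k$.
\end{prop}

\begin{proof}
Write $\vep=\vep_N\vep_p$ as a product of characters modulo $N$ and modulo $p$.
Let $\cW$ be the space of functions $\phi:\GL_2(\Qp)\to k$ such that, for all $g$
and all $g_0\in I$,
$$\phi(gg_0)=\vep_p(g_0)^{-1}\phi(g),\quad\phi(pg)=\vep_N(p)\phi(g),\quad
\sum_{a=0}^{p-1}\phi\bigl(g\mat pa01\bigr)=\alpha\,\phi(g).$$
The group $\GL_2(\Qp)$ acts on $\cW$ by $(g'\phi)(g)=\phi(g'^{-1}g)$. Define
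$\res:\cW\to V_k$ by
$$\res(\phi)(a+p^j\Zp)=\alpha^{-j}\phi\bigl(\mat{p^j}a01\bigr).$$
For $g_0\in I$ and $a\in\Zp$ we have
\begin{equation}\label{eq:iwahori}
g_0\mat{p^j}a01=\mat{p^j}{g_0(a)}01g_0',\qquad g_0'\in I,\quad\vep_p(g_0')=\vep_p(g_0).
\end{equation}
Hence $\res(g_0\phi)=\vep_p(g_0)\,g_0\res(\phi)$.

Let $\widetilde\Gamma\subset\GL_2(\Z[1/p])$ consist of the matrices of positive
determinant that are upper triangular modulo $N$. Strong approximation gives
$\GL_2(\Qp)=\widetilde\Gamma I$, and $\widetilde\Gamma\cap I=\Gamma_0(Np)$. So
$$W(D)(\gamma g_0)=\vep_N(\gamma)\,\vep_p(g_0)^{-1}\,\xi(\gamma^{-1}D)
\qquad(\gamma\in\widetilde\Gamma,\ g_0\in I)$$
is well defined. The function $W(D)$ lies in $\cW$: the third condition follows
from the $U_p$-relation for $\xi$ and \eqref{eq:iwahori}. By construction,
$$W(\gamma D)=\vep_N(\gamma)\,\gamma W(D)\quad(\gamma\in\widetilde\Gamma),
\qquad\res W(D)=\Xi(D).$$

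Now suppose that $\sum_cb_c\nu_{c/n}=0$. Put
$$\xi'=\sum_cb_c\,\xi|u(c/n),\qquad W'(D)=\sum_cb_c\,u(-c/n)\,W(u(c/n)D).$$
Then $W'(D)(1)=\xi'(D)$. Let $M=Nn^2$, and let $\Gamma'$ be the principal
congruence subgroup of level $M$ in $\SL_2(\Z[1/p])$. We have
$W'(\gamma D)=\gamma W'(D)$ for $\gamma\in\Gamma'$. Our assumption says that
$\phi=W'(\{\infty,0\})$ satisfies $\res(\phi)=0$.

We claim that $\phi$ is fixed by $u(\Qp)$. It is fixed by $\diag(p^j,p^{-j})$
whenever $p^j\equiv1\pmod M$. After left multiplication by such a matrix with $j$
large, any upper triangular matrix lies in $\mat{p^e}a01\Qp^\times I$ for some
$e\ge0$ and $a\in\Zp$. So $\phi$ vanishes on all upper triangular matrices.

The map $g\mapsto g(\Zp)$ identifies $\GL_2(\Qp)/\Qp^\times I$ with the set of
discs in $\PP^1(\Qp)$. Thus $\phi$ lies in the subspace $\cW_\infty$ of functions
that vanish at $g$ whenever $\infty\notin g(\Zp)$. If a disc $g(\Zp)$ contains
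$\infty$, then exactly one of its $p$ subdiscs $g\mat pa01(\Zp)$ does. The
resulting descending chains, starting from any two discs containing $\infty$,
eventually coincide. The third condition defining $\cW$ therefore gives
$\dim\cW_\infty\le1$. The divisible group $u(\Qp)$ preserves $\cW_\infty$, and
must act trivially on it because $k^\times$ is finite. This proves the claim.

The cocycle $\gamma\mapsto W'(\{0,\gamma0\})$ on $\Gamma'$ vanishes on
$\ub(M\Z[1/p])$, which fixes $0$. At $u(x)$ with $x\in M\Z[1/p]$ its value is
$u(x)\phi-\phi=0$. So it vanishes on $G(p,M)$. Evaluating at the identity and
using \eqref{eq:csp}, we get $\xi'(\{0,\gamma0\})=0$ for all $\gamma$ in some
$\Gamma(M')$. Since $\xi'$ is invariant under $\Gamma(Mp)$, it is degenerate.

Finally, write $b_c=\sum_\psi b_\psi\psi^{-1}(c)$, so that
$\xi'=\sum_\psi b_\psi\xi_\psi$. The representations $\rhob\otimes\psi$ are
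pairwise non-isomorphic, because $\rhob$ is unramified at the primes dividing
$n$. By Lemmas~\ref{lem:degenerate} and~\ref{lem:ihara}, every $b_\psi$ is zero.
Hence so is every $b_c$.
\end{proof}

\section{Analytic $\mu$-invariants}\label{sec:analytic}

\subsection{Auxiliary primes}

We need a rigid configuration of rational cusps for which the determinant of
each pair is admissible.

\begin{lemma}\label{lem:primes}
There are integers $A_1,\dots,A_S$ and $B_1,\dots,B_S$, depending only on $p$ and
$N$, such that:
\begin{enumerate}
\item $A_a\equiv0\pmod{Np}$, $B_b\equiv1\pmod N$ and $B_b\equiv-1\pmod p$;
\item the points $x_a=A_a/(1+A_a)$ and $y_b=(1+B_b)/B_b$ form a rigid
configuration;
\item every difference $q_{ab}=B_b-A_a$ is a prime.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $A\mapsto A/(1+A)$ and $B\mapsto(1+B)/B$ are homeomorphisms onto $p\Zp$
from $p\Zp$ and $-1+p\Zp$ respectively. By Proposition~\ref{prop:exist},
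conditions (1) and (2) hold whenever
$$A_a=A_a^0+Np^es_a,\qquad B_b=B_b^0+Np^es'_b\qquad(s_a,s'_b\in\Z),$$
for suitable fixed $A_a^0$, $B_b^0$ and $e\ge1$.

We use the following case of \cite[Cors.~1.7 and~1.9]{GT} (see also \cite{Bal}).
Consider finitely many affine-linear forms with integer coefficients, of
complexity at most one. Suppose that their homogeneous parts are simultaneously
positive somewhere, and that their product has no fixed prime divisor. Then the
forms take prime values simultaneously.

The $S^2$ forms $B_b-A_a$ in the variables $s_a,s'_b$ have complexity at most
one. Indeed, given one of them, divide the others into those that involve $s_a$
and those that do not. The given form lies in the affine span of neither class.
The positivity condition is clear. The forms are always prime to $Np$, and for
$\ell\nmid Np$ we can arrange that all $A_a\equiv0$ and all $B_b\equiv1$ modulo
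$\ell$. The lemma follows.
\end{proof}

Fix these integers and let $\cQ$ be the set of the primes $q_{ab}$. Each is
congruent to $1$ modulo $N$ and to $-1$ modulo $p$, and so is admissible. Put
$$\gamma_{ab}=\begin{pmatrix}1+A_a&1+B_b\\A_a&B_b\end{pmatrix}\in I,\qquad
r_a=\gamma_{ab}(\infty),\qquad s_b=\gamma_{ab}(0).$$
The cusp $r_a$ does not depend on $b$, and $s_b$ does not depend on $a$. We have
$\det\gamma_{ab}=q_{ab}$. The matrix $h(x_a,y_b)\gamma_{ab}$ is diagonal in
$\GL_2(\Zp)$, and so commutes with $\pr_i$.

\subsection{Counting good characters}

\begin{thm}\label{thm:count}
Let $m$ be admissible, with no prime factor in $\cQ$ and none less than $2S$.
Then
$$\sum_{1\le a,b\le S}\mathcal G(mq_{ab})\ \ge\ \prod_{\ell\mid m}(\ell-2S)-S^2-C_0.$$
\end{thm}

\begin{proof}
Let $\cZ$ be the set of $j\in\{0,\dots,m-1\}$ for which the $2S$ integers
$1+A_a+jA_a$ and $1+B_b+jB_b$ are all prime to $m$. Each of them excludes at most
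one class modulo each prime $\ell\mid m$. Hence
$$\#\cZ\ge\prod_{\ell\mid m}(\ell-2S).$$
For $j\in\cZ$ put $g_j=\mat1j0m\in I$ and $\Xi_j(D)=g_j^{-1}\,\Xi(g_jD)$.

Fix $a$ and $b$, and write $n=mq_{ab}$. The matrix
$$g_j\gamma_{ab}=\begin{pmatrix}1+A_a+jA_a&1+B_b+jB_b\\mA_a&mB_b\end{pmatrix}$$
has determinant $n$. Both of its columns are primitive, and its lower left entry
is divisible by $Np$. Choose $\gamma_j\in\Gamma_0(Np)$ with the same first column.
Then
$$g_j\gamma_{ab}=\gamma_j\mat1{c_j}0n,\qquad\gcd(c_j,n)=1.$$
The class of $c_j$ modulo $n$ determines the row lattice $\Z^2g_j\gamma_{ab}$. It
therefore determines $\Z^2g_j$, and hence $j$. So the $c_j$ are distinct modulo
$n$. Since $\mat1{c_j}0n=u(c_j/n)\diag(1,n)$, equation \eqref{eq:equiv} gives
\begin{equation}\label{eq:edge}
\gamma_{ab}^{-1}\,\Xi_j(\{r_a,s_b\})
=(g_j\gamma_{ab})^{-1}\,\Xi\bigl(g_j\gamma_{ab}\{\infty,0\}\bigr)
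=\vep(\gamma_j)\,t(n)\,\nu_{c_j/n}.
\end{equation}

For $v=(v_j)\in k^{\cZ}$ write $\Xi_v=\sum_jv_j\Xi_j$. We draw two conclusions
from \eqref{eq:edge}. By Proposition~\ref{prop:indep}, the linear map
$v\mapsto\Xi_v(\{r_a,s_b\})$ is injective. By Proposition~\ref{prop:rank}, the
linear map
$$v\mapsto\pr_i\bigl(h(x_a,y_b)\,\Xi_v(\{r_a,s_b\})\bigr)$$
has rank at most $\mathcal G(mq_{ab})+1$.

Let $K\subset k^{\cZ}$ be the intersection of the kernels of these $S^2$ latter
maps. Then
$$\dim K\ge\#\cZ-\sum_{a,b}\mathcal G(mq_{ab})-S^2.$$
For $v\in K$ put $P_a=\Xi_v(\{r_1,r_a\})$ and $Q_b=\Xi_v(\{r_1,s_b\})$. Since
$Q_b-P_a=\Xi_v(\{r_a,s_b\})$, these measures solve \eqref{eq:system}. The
solution determines $v$, as $v\mapsto Q_1$ is already injective.
Theorem~\ref{thm:rigid} now gives $\dim K\le C_0$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:2}]
Take $c=S^{-2}$ and $C=(2S+S^2+C_0)/S^2$. If $m<2S$, then $cm-C<0$ and there is
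nothing to prove. Otherwise apply Theorem~\ref{thm:count} and choose the largest
term of the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:1}]
We use the following case of Wirsing's theorem \cite{Wi}. Let $\mathcal P$ differ
by a finite set from the set of primes $\ell\not\equiv1\pmod p$. Then the number
of integers up to $Y$ with all prime factors in $\mathcal P$ is asymptotic to a
positive constant times $Y(\log Y)^{-1/(p-1)}$. The same holds for squarefree
integers. In particular, $\cX$ has $O(X^2(\log X)^{-1/(p-1)})$ members of
conductor at most $X$. It thus suffices to prove a lower bound of the same order
for the good ones.

Let $q_0=\max\cQ$. Choose $\eta>0$ with $(2S+S^2q_0)\eta\le1/4$, and then an
integer $\ell_0\ge\max(2S,q_0,Np,12/\eta)$. Let $\mathcal M$ be the set of
admissible integers whose prime factors all exceed $\ell_0$. Let $R(Y)$ be the
number of its elements up to $Y$, and put $\sigma(m)=\sum_{\ell\mid m}1/\ell$.

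For large $Y$ the asymptotic formula gives $R(Y/\ell)\le2R(Y)/\ell$ for all
$\ell\le\sqrt Y$. For larger $\ell$ we use $R(Y/\ell)\le Y/\ell$. Hence
$$\sum_{m\in\mathcal M,\ m\le Y}\sigma(m)\le\sum_{\ell>\ell_0}\frac{R(Y/\ell)}{\ell}
\le\frac{2R(Y)}{\ell_0}+O(\sqrt Y)\le\frac{\eta R(Y)}4.$$
So at most $R(Y)/4$ of these $m$ have $\sigma(m)>\eta$. Since
$R(Y/2)\sim R(Y)/2$, at least $R(Y)/5$ elements $m\in\mathcal M$ satisfy
$Y/2<m\le Y$ and $\sigma(m)\le\eta$.

Take such an $m$. Then $\prod_{\ell\mid m}(\ell-2S)\ge(1-2S\eta)m$. For
$q\in\cQ$, at most $\sum_{\ell\mid m}\varphi(mq/\ell)\le q_0\eta m$ characters
modulo $mq$ have conductor not divisible by $m$. After we discard these, the sum
in Theorem~\ref{thm:count} is still at least $3m/4-S^2-C_0$. This exceeds $m/2$
for large $Y$. Hence, for some $q\in\cQ$, there are at least $m/(2S^2)$ good
primitive characters of conductor $m$ or $mq$.

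These characters lie in $\cX$. Different $m$ give different characters, because
$m$ is the part of the conductor composed of primes greater than $\ell_0$. Taking
$Y=X/q_0$, we obtain $\gg Y\,R(Y)\gg X^2(\log X)^{-1/(p-1)}$ good characters of
conductor at most $X$. The sign $\kappa$ was arbitrary, so the proof is complete.
\end{proof}

Corollary~\ref{mcor:1} follows by applying \cite[Thms.~1 and~2]{EPW} to
$\rhob\otimes\psi$. These theorems are proved there for every $i$.

\begin{remark}\label{rem:limits}
The proof of Theorem~\ref{thm:count} intersects $S^2$ subspaces of $k^{\cZ}$. It
gives no further information once their codimensions add up to $\#\cZ$. This is
why we obtain neither density one nor the vanishing for a prescribed $\psi$. The
condition $p\nmid\varphi(n)$ is essential to our proof of
Proposition~\ref{prop:rank}. Without it the measures $\nu_\psi$ need not span the
same space as the $\nu_{c/n}$.
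\end{remark}

\section{Applications to Selmer groups and examples}

\subsection{Algebraic $\mu$-invariants}

We use Kato's integral divisibility \cite[Thm.~17.4(3)]{Ka}. See
\cite[Thm.~3.25]{SU} for the formulation with canonical periods.

\begin{thm}[Kato]\label{thm:kato}
Let $g$ be a $p$-ordinary newform of weight at least two and level prime to $p$.
Suppose that $\rho_g(G_{\Q(\mu_{p^\infty})})$ contains $\SL_2(\Zp)$ in a suitable
basis of a stable lattice. Then for every $i$ the characteristic power series of
the dual Selmer group of $g\otimes\omega^i$ divides the corresponding $p$-adic
$L$-function, without inverting $p$. In particular
$\mu^{\alg}(g,\omega^i)\le\mu^{\an}(g,\omega^i)$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{mcor:2}]
Let $g$ be as in (Im), and let $\psi\in\cX$ satisfy
$\mu^{\an}(\rhob\otimes\psi,\omega^i)=0$. The newform $g_\psi$ attached to
$\rho_g\otimes\psi$ is $p$-ordinary and has level prime to $p$. Its
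$p$-stabilization lies in $\Hida(\rhob\otimes\psi)$.

Let $J\subset G_{\Q(\mu_{p^\infty})}$ be the preimage of $\SL_2(\Zp)$ under
$\rho_g$. Then $\rho_g(J\cap\ker\psi)$ is normal in $\SL_2(\Zp)$, and the quotient
is abelian of order prime to $p$. For odd $p$ the abelianization of $\SL_2(\Zp)$
is a $p$-group, so this quotient is trivial. Thus Theorem~\ref{thm:kato} applies
to $g_\psi$ and gives $\mu^{\alg}(g_\psi,\omega^i)=0$.

By \cite[Thm.~1]{EPW} we get $\mu^{\alg}(\rhob\otimes\psi,\omega^i)=0$. By
Theorem~\ref{mthm:1} the characters $\psi$ in question have positive lower
density. The remaining assertions are \cite[Thm.~2 and Cor.~1]{EPW}, whose
hypotheses now hold.
\end{proof}

\subsection{Examples}

\begin{example}
Let $\mathcal E/\Q$ be an elliptic curve with good ordinary reduction at
$p\ge5$, and suppose that its mod $p$ representation is surjective. By Serre's
lifting lemma the $p$-adic representation is surjective as well, so (Im) holds.
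For a positive proportion of $\psi\in\cX$, both $\mu$-invariants of
$\mathcal E\otimes\psi$ over the cyclotomic $\Zp$-extension therefore vanish. So
do those of every form in its Hida family, whatever the weight and level. No
lower bound on $p$ in terms of $\mathcal E$ is required.
\end{example}

\begin{example}
Take $p=11$ and the Hida family through $X_0(11)$ studied in \cite{EPW}. Here
$N=1$. The family contains the $11$-stabilization of Ramanujan's cusp form of
weight $12$, whose $11$-adic representation has image containing
$\SL_2(\Z_{11})$ \cite{SwD}. So (Im) holds. For each $i$ we obtain
$\gg X^2(\log X)^{-1/10}$ characters $\psi$, of conductor at most $X$ and prime to
$11$, for which both $\mu$-invariants at $\omega^i$ vanish throughout the twisted
family.
\end{example}

\end{document}
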